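# Global entropy solutions of the Euler equations of gas dynamics for all non-isothermal data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the full compressible Euler system on the torus in dimension $d\ge2$. Every datum of finite mass, energy and entropy whose temperature is not constant has infinitely many global entropy solutions. The temperature hypothesis cannot be dropped: some isothermal finite-energy datum has no entropy solution. This answers a question of Feireisl. If one imposes the minimum entropy principle and asks only for conservation of total energy, global solutions exist for all finite-energy data with specific entropy bounded below.

## 1. Results

Let $d\ge2$, $\gamma>1$, $c_v=1/(\gamma-1)$ and $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. For density $\rho$, velocity $u$ and temperature $\vartheta$, put
$$m=\rho u,\quad p=\rho\vartheta,\quad E=\tfrac12\rho|u|^2+c_vp,\quad s=\log(p/\rho^\gamma),\quad S=\rho s=:\Phi(\rho,p).$$
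The Euler system with its entropy inequality is
$$\begin{aligned}&\partial_t\rho+\operatorname{div}m=0,&&\partial_tm+\operatorname{div}(\rho u\otimes u)+\nabla p=0,\\&\partial_tE+\operatorname{div}((E+p)u)=0,&&\partial_tS+\operatorname{div}(Su)\ge0.\end{aligned}\tag{1}$$
All densities and fluxes are zero in vacuum.

A *datum* is a state with positive mass and $\rho_0,E_0,S_0\in L^1$. We write $\mathcal E_0=\int E_0$. The datum is *isothermal* if $\vartheta_0$ is a.e. constant on $\{\rho_0>0\}$.

An *entropy solution* has all densities and fluxes in $L^1_{\rm loc}([0,\infty)\times\mathbb T^d)$ and satisfies the weak form of (1), initial terms included [2, §1.2.2]. A solution is *tame* on an open time interval if $\rho^{\pm1}$, $\vartheta^{\pm1}$ and $u$ are bounded on each compact subinterval.

Feireisl's 2026 survey asks [2, Open problem I]: "does the Euler system admit a globally defined entropy admissible weak solution for any finite energy initial data?" It records the problem as open even for bounded data.

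### Previous results

- For (1), convex integration [3] gives global entropy solutions for special data [4, 5, 7]. It gives local-in-time solutions for a dense set of data [6].
- For general data, only measure-valued solutions of (1) were known [8, 9].
- For the isentropic system with $\gamma\le1+2/d$, global solutions are known for a dense set of data. Chen, Vasseur and Yu [10] obtained the total energy inequality, and Boutros and Markfelder [11] the local one.
- For the incompressible equations, the recent preprint [12] obtains the total energy inequality for every $L^2$ datum.

### New results

**Theorem 1.** Every non-isothermal datum has infinitely many global entropy solutions that are tame on $(0,\infty)$.

No smallness, regularity or boundedness is assumed, and vacuum is allowed.

**Theorem 2.** There is a datum with $\rho_0=\vartheta_0=1$ and $u_0\in L^2$ that has no entropy solution on any interval $[0,T)$.

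The definition of entropy solution contains no minimum principle for $s$, and the proof of Theorem 1 uses this freedom. The last result keeps that principle. Fix $\underline s\in\mathbb R$. Call a global solution *admissible* if it satisfies the mass, momentum and entropy relations of (1) with their initial data, $s\ge\underline s$, and $\int E(t)=\mathcal E_0$ for a.e. $t$. This class has weak–strong uniqueness [2, 9].

**Theorem 3.** Every datum with $s_0\ge\underline s$ has an admissible solution. There is $T^*\in[0,\infty]$ such that all admissible solutions coincide on $(0,T^*)$. If $T^*<\infty$, there are admissible solutions that are tame and satisfy the local energy equation on $(T^*,\infty)$. They have infinitely many different restrictions to each interval $(T^*,T^*+\eta)$.

**What is not proved.** The solutions in Theorem 1 need not stay bounded as $t\downarrow0$. Theorem 3 does not assert the local energy equation on $[0,T^*]$. I do not decide whether every bounded isothermal datum has an entropy solution. Renormalized entropy inequalities are not considered.

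### Method and credit

Mengual and Székelyhidi [1] start a subsolution from a prescribed vortex sheet by splitting it into copies that separate from time zero. A Reynolds stress absorbs the error, and the energy released pays for that stress. Here every fluid particle is split into such a fan. In Theorem 1 the payment comes from moving heat from hot gas to cold gas.

I also use the Baire method of [3], the treatment of the energy flux as an unknown [15, 16], the smoothing of measure-valued solutions [10, 11, 13], and the removal of energy defects by restarting [8, 14]. Theorem 3 is a compressible counterpart of [12]. I know only the statement of that preprint, and its proof may overlap with Section 4.

**Conventions.** By Galilean invariance we assume $\int m_0=0$, except in Section 6. We use the standard operator $\mathcal R$ of order $-1$ that maps a mean-zero vector field $f$ to a symmetric traceless matrix field with $\operatorname{div}\mathcal Rf=f$. Both $\mathcal R$ and $\nabla\Delta^{-1}$ have integrable kernels.

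## 2. Convex integration at prescribed pressure

Let $w=(\rho,m,S,A,J,P)$, where $A$ is a symmetric matrix, and put $e(w)=\frac12\operatorname{tr}A+c_vP$. We relax (1) to the linear system
$$\partial_t\rho+\operatorname{div}m=0,\qquad\partial_tm+\operatorname{div}(A+PI)=0,\qquad\partial_tS+\operatorname{div}J\ge0,\tag2$$
$$\partial_te(w)+\operatorname{div}Q=0.\tag3$$
For $z=(\rho,m,S,A,J,Q)$ let
$$\mathcal Lz=\big(\partial_t\rho+\operatorname{div}m,\ \partial_tm+\operatorname{div}A,\ \partial_tS+\operatorname{div}J,\ \tfrac12\partial_t\operatorname{tr}A+\operatorname{div}Q\big).$$
The gas state with pressure $P>0$, velocity $v$ and specific entropy $\sigma$ is
$$z_P(v,\sigma)=\big(\varrho,\ \varrho v,\ \varrho\sigma,\ \varrho v\otimes v,\ \varrho\sigma v,\ (\tfrac12\varrho|v|^2+(c_v+1)P)v\big),\qquad\varrho=P^{1/\gamma}e^{-\sigma/\gamma}.$$

Let $\Sigma$ be $\mathbb R$ or $[\underline s,\infty)$. Call $w$ *$\Sigma$-strict* if $P>0$ and, for every $Q$, the point $z$ is interior to the convex hull of $z_P(\mathbb R^d\times\Sigma)$.

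Put $N(z)=|S|+|J|+|Q|$. Let $N_P^*(z)$ be the infimum of $\sum\alpha_iN(z_i)$ over finite convex combinations $z=\sum\alpha_iz_i$ of such states.

**Proposition 4.** Let $(\bar w,\bar Q)$ be continuous on $(t_0,\infty)\times\mathbb T^d$, with $\bar w$ $\Sigma$-strict. There are a locally finite partition into relatively compact boxes $\Omega$ and a field $z=z_{\bar P}(v,\sigma)$ such that, for each box, $(v,\sigma)$ takes finitely many values in $\mathbb R^d\times\Sigma$ and
$$\mathcal L\big(1_\Omega(z-\bar z)\big)=0\quad\text{on }\mathbb R\times\mathbb T^d.\tag4$$
There are infinitely many choices in each box. If $N^*_{\bar P}(\bar z)\le H$ with $H$ continuous, we may also require $\int_\Omega N(z)\le\int_\Omega(H+1)$.

*Proof.* **Localization.** At a given point, write $\bar z$ as a convex combination, with positive weights, of distinct states $z_i=z_{\bar P}(v_i,\sigma_i)$, $1\le i\le n$, that span affinely. Mixing with a nearly optimal representation, we can arrange $\sum\alpha_iN(z_i)<H+\frac12$.

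Keep $(v_i,\sigma_i)$ fixed. Near that point, the map $\beta\mapsto\sum\beta_iz_i$ on $\{\sum\beta_i=0\}$ has a continuous right inverse $\mathcal B$. Hence locally $\bar z=\sum\bar\alpha_iz_i$, with continuous positive weights obeying the same bound. Choose boxes whose closures lie in such neighbourhoods, and fix one box.

**Waves.** Given $i\ne j$, choose a unit vector $\xi\perp v_i-v_j$ and put $\zeta=(-v_i\cdot\xi,\xi)$. Let $L(\zeta)$ be the symbol of $\mathcal L$. Then
$$L(\zeta)z_i=L(\zeta)z_j=(0,0,0,(c_v+1)\bar P\,v_i\cdot\xi),$$
so $z_i-z_j\in\ker L(\zeta)$. Also $L(\zeta)$ is onto, as one sees by choosing $m,A,J,Q$ in turn.

The homogeneous polynomial matrix
$$\Pi=\det(LL^T)I-L^T\operatorname{adj}(LL^T)L$$
satisfies $L\Pi=0$, and $\Pi(\zeta)$ is a nonzero multiple of the identity on $\ker L(\zeta)$. Let $\hat z\in\ker L(\zeta)$ and let $\chi$ be a cutoff. Applying $\Pi(\partial)$ to a suitable multiple of $\chi\hat z\sin(k\zeta\cdot(t,x))$ gives a solution of $\mathcal L\omega_k=0$, supported in $\operatorname{supp}\chi$, with
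$$\omega_k=\chi\hat z\sin(k\zeta\cdot(t,x))+O(1/k).$$

**Perturbation.** Let $X_0$ be the set of continuous maps $\alpha$ from $\bar\Omega$ to the open probability simplex for which $z=\sum\alpha_iz_i$ satisfies (4).

Given $\alpha\in X_0$, divide $\Omega$ into small cells. At the centre of a cell, let $\alpha_i\ge\alpha_j$ be the two largest weights. Then $\alpha_j\ge(1-|\alpha|^2)/(2n)$. Take $\kappa=\alpha_j/2$ and $\hat z=\kappa(z_i-z_j)$, both evaluated at the centre. Take $0\le\chi\le1$ supported in the cell and equal to $1$ on half of it. Add to $\alpha$ the function
$$\kappa\chi\sin(k\zeta\cdot(t,x))(e_i-e_j)+\mathcal B\big[\omega_k-\kappa\chi\sin(k\zeta\cdot(t,x))(z_i-z_j)\big].$$
This changes $z$ by exactly $\omega_k$. The second term is uniformly small if the cells are small and $k$ is large. We obtain $\alpha^k\in X_0$ with $\alpha^k\rightharpoonup\alpha$ and
$$\liminf_k\|\alpha^k\|_2^2\ge\|\alpha\|_2^2+c_n\int_\Omega(1-|\alpha|^2)^2.\tag5$$

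**Baire argument.** The weak $L^2$ closure $X$ of $X_0$ is compact and metrizable, and its elements satisfy (4). The lower semicontinuous function $\|\alpha\|_2^2$ has a dense set of continuity points in $X$.

Approximate such a point by elements of $X_0$. The convergence is then strong, and (5) with a diagonal argument gives $|\alpha|=1$ a.e. So $\alpha$ takes values in the vertices of the simplex.

Since $\bar\alpha$ does not take vertex values, each weak neighbourhood of $\bar\alpha$ contains infinitely many continuity points. A small enough neighbourhood gives the bound on $\int N(z)=\int\sum\alpha_iN(z_i)$. ∎

If $(\bar w,\bar Q)$ solves (2) and (3), the resulting gas has pressure $\bar P$ and is a tame solution of (1) for $t>t_0$. By (4), it has the same total mass and energy as $\bar w$ at a.e. time.

The next lemma shows that both $J$ and $Q$ are unconstrained when $\Sigma=\mathbb R$.

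**Lemma 5.** Suppose $\rho,P>0$, $A>m\otimes m/\rho$, and $S<\rho\sigma<\Phi(\rho,P)$ for some $\sigma\in\mathbb R$. Then $w$ is $\mathbb R$-strict for every $J$. With $\bar v=(\operatorname{tr}A/\rho)^{1/2}$,
$$N_P^*(z)\le N(z)+C\rho\Big(\bar v^3+(1+\bar v)\big(|\sigma|+e^{\sigma/\gamma}P^{1-1/\gamma}\big)\Big).\tag6$$

*Proof.* Fix $P$ and $\sigma$. Let $\mathcal K$ be the convex hull of the pairs $(z',H)$ with $z'\in z_P(\mathbb R^d\times\mathbb R)$ and $H\ge N(z')$. Letting the entropy tend to $+\infty$ at zero velocity shows $(0,0)\in\bar{\mathcal K}$.

Average $z_P(v,\sigma)$ over the Gaussian law of $v$ with mean $m/\rho$ and second moment $A/\rho$. Give this average the weight $\rho e^{\sigma/\gamma}P^{-1/\gamma}<1$, and give the remaining weight to $(0,0)$. We get a point of $\bar{\mathcal K}$ with the required $\rho,m,A$ and with entropy $\rho\sigma$. For suitable $C$, its last coordinate is at most half the second term on the right of (6).

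For a unit vector $\xi$, consider the states with velocity and entropy
$$(0,-n),\qquad(-n\xi,-n^4),\qquad(n\xi,0).$$
Divide each pair $(z',N(z'))$ by $N(z')$ and let $n\to\infty$. The limits are recession directions of $\bar{\mathcal K}$. They have $H=1$ and, respectively, $S=-1$, $J=\xi$, $Q=\xi$, with all other entries zero. Adding multiples of them, we reach the prescribed $S,J,Q$.

Thus $\bar{\mathcal K}$ contains every $(z,H)$ that satisfies the hypotheses and has $H$ greater than the right side of (6). This set is open and $\mathcal K$ is convex, so it lies in the interior of $\mathcal K$. ∎

## 3. Relaxed solutions

In this section $\Sigma=[\underline s,\infty)$. Multiplying $\rho,m,p$ by a constant shifts $s$ by a constant, so we take $\underline s=0$.

As a function of $U=(\rho,m,S)$, the energy
$$E(U)=\frac{|m|^2}{2\rho}+c_v\big(\rho e^{S/(\gamma\rho)}\big)^\gamma$$
is strictly convex on $\{\rho>0,\ S\ge0\}\cup\{0\}$. Extended by $+\infty$, it is lower semicontinuous. Write $\mathcal E(U)=\int E(U)$ and $w(U)=(U,\,m\otimes m/\rho,\,Sm/\rho,\,p)$.

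Let $\Gamma$ be the closed convex cone generated by the vectors
$$(1,\ v,\ \sigma,\ v\otimes v,\ \sigma v,\ e^{\sigma/\gamma}),\qquad v\in\mathbb R^d,\ \sigma\ge0.$$
Define $\mathcal C=\{w:\ P\ge0,\ (\rho,m,S,A,J,P^{1/\gamma})\in\Gamma\}$. It contains every $w(U)$.

**Lemma 6.**

(a) $\mathcal C$ is closed and convex. It is preserved by increasing $P$ and by adding a nonnegative matrix to $A$.

(b) On $\mathcal C$ we have $A\ge0$ and $|U|+|J|\le C(1+e(w))^{(\gamma+1)/(2\gamma)}$. Also $E(U)\le e(w)$, with equality only if $w=w(U)$.

(c) Let $w\in\mathcal C$ with $\rho>0$. If $\delta>0$, $R$ is positive definite and $P'>e^\delta P$, then $w'=(\rho,m,S+\delta\rho,A+R,J+\delta m,P')$ is $\Sigma$-strict.

*Proof.* (a) Rescale the generators and let $|v|\to\infty$ or $\sigma\to\infty$. This shows that $\Gamma$ contains $(0,0,0,v\otimes v,0,0)$ and $(0,\dots,0,1)$. Convexity of $\mathcal C$ then follows from concavity of $P^{1/\gamma}$.

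(b) Write $Z=P^{1/\gamma}$ and, for $a\in\mathbb R^d$, $A_a=A-m\otimes a-a\otimes m+\rho\,a\otimes a$. For positive combinations of generators, the Jensen and Cauchy–Schwarz inequalities give
$$A_a\ge0,\qquad0\le\rho,S\le CZ,\qquad Z\ge\rho e^{S/(\gamma\rho)},\qquad|J-Sa|^2\le CZ\operatorname{tr}A_a.$$
These pass to the closure, where $\rho=0$ forces $m=0$ and $S=0$. Taking $a=0$ gives the growth bound. Taking $a=m/\rho$, or $a=0$ in vacuum, gives the last assertion.

(c) Suppose not. Then a nonconstant affine function $\ell$ is nonnegative on all states $z_{P'}$ and satisfies $\ell(z')\le0$ for some choice of $Q$. Cubic growth in $v$ forces its $Q$-coefficient to vanish. Dividing by $\varrho$ gives
$$F(v,\sigma):=a+b\cdot v+v\cdot Bv+(a'+b'\cdot v)\sigma+ke^{\sigma/\gamma}\ge0,$$
where $kP'^{1/\gamma}$ is the constant term of $\ell$. Hence $B\ge0$ and $k\ge0$.

The function $F(v,\sigma+\delta)$ defines a linear functional that is nonnegative on $\Gamma$. Evaluating it at $w$ gives
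$$\ell(z')\ge B:R+k\big(P'^{1/\gamma}-(e^\delta P)^{1/\gamma}\big).$$
So $B=0$ and $k=0$. Then $b=b'=0$, and $a,a'\ge0$ are not both zero. Therefore $\ell(z')=a\rho+a'(S+\delta\rho)>0$, a contradiction. ∎

A *relaxed solution* is a bounded, weak-* measurable family of measures $w(t)$ on $\mathbb T^d$ with two properties:

- it solves (2) with a given initial value of $U$;
- for a.e. $t$, $\int\varphi\,dw(t)\in\mathcal C$ for every continuous probability density $\varphi$.

These properties are preserved by convex combinations and bounded weak-* limits.

By mollification and Lemma 6(b), $U$ and $J$ are bounded in $L^{2\gamma/(\gamma+1)}$. The absolutely continuous part of $w$ lies in $\mathcal C$, and the singular parts of $A$ and $P$ are nonnegative. Hence, for a.e. $t$,
$$\mathcal E(U(t))\le\int e(w(t)),\quad\text{with equality only if }w(t)=w(U(t)).\tag7$$
By (2), $U$ has one-sided weak limits at every time, and they equal $U(t)$ for a.e. $t$.

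**Lemma 7.** Every datum $U_0$ with $s_0\ge0$ has a global relaxed solution with $\int e(w(t))\le\mathcal E(U_0)$.

*Proof.* Heat mollification, Jensen's inequality and Fourier truncation give smooth data converging to $U_0$ in $L^1$. They can be chosen with $\rho>0$, $s\ge0$, velocity a trigonometric polynomial of degree at most $n$, and energy at most $\mathcal E(U_0)+o(1)$.

With $\Pi_n$ the Fourier projection and $v=\Pi_nv$, solve
$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad\partial_ts+v\cdot\nabla s=0,$$
$$\Pi_n\big(\partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\nabla p\big)=-v/n.$$
In Lagrangian coordinates this is a locally Lipschitz ODE for $v$ and its flow in $C^1$. Testing with $v$ gives $\frac d{dt}\mathcal E=-\|v\|_2^2/n$.

Thus $v\in L^2_tC^k_x$ for every $k$. On bounded time intervals this bounds the flow and $\rho^{\pm1}$, and the energy then bounds $v$. So the solution is global. Since $v/n\to0$ in $L^2_{t,x}$, a weak-* limit of the fields $w(U^n)$ has the required properties. ∎

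To *restart* at time $\tau$ means to keep a relaxed solution up to $\tau$ and continue it by Lemma 7 from $U(\tau-)$. Afterwards its energy is at most $\mathcal E(U(\tau-))$.

The next lemma smooths a relaxed solution without changing its datum.

**Lemma 8.** Let $w$ be a relaxed solution on $(t_0,\infty)$ with positive mass and zero total momentum. Suppose $\int e(w(t))\le\mathcal E_0-g(t)$, where $g$ is positive and nondecreasing.

Then there is a relaxed solution $\bar w$ with the same datum that is smooth and $\Sigma$-strict for $t>t_0$, with $\int e(\bar w)<\mathcal E_0$. It stays strict if $\bar P$ is increased. If $w$ is smooth on some $[t_0,t_0+\eta]\times\mathbb T^d$, then $\bar w-w$ vanishes to infinite order at $t_0$.

*Proof.* Take $t_0=0$. A *ramp* is a smooth convex function on $[0,\infty)$ that vanishes to infinite order at $0$, is strictly increasing, and is affine on $[1,\infty)$. There are ramps whose first two derivatives lie below any given positive nondecreasing function. To get one, let the second derivative be a sum of sufficiently small bumps accumulating at $0$.

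**Step 1: a fan of copies.** The substitution $v\mapsto v+b$ induces the map
$$\mathcal T_bw=(\rho,\ m+\rho b,\ S,\ A+m\otimes b+b\otimes m+\rho\,b\otimes b,\ J+Sb,\ P),$$
which preserves $\mathcal C$. For a ramp $\varepsilon$ and $y\in\mathbb R^d$, set
$$w^y(t,x)=\mathcal T_{\varepsilon'(t)y}\,w(t,x-\varepsilon(t)y).$$
This solves (2) with the same datum, except for a force $\varepsilon''y\rho^y$ in the momentum equation.

Average over a standard Gaussian $y$. By Gaussian integration by parts, the averaged force is $-\nabla(\varepsilon\varepsilon''\rho)$, where $\rho>0$ is now the averaged density. Add $\varepsilon\varepsilon''\rho I\ge0$ to $A$. The result is a relaxed solution that is smooth in $x$.

Its energy has increased by $\frac d2(\varepsilon'^2+\varepsilon\varepsilon'')\int\rho$. Choose $\varepsilon$ so that this is at most $g/4$. The new solution is bounded on $[t,\infty)\times\mathbb T^d$ by a finite nonincreasing function $K(t)$.

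**Step 2: averaging in time.** Let $\lambda$ be the derivative of a ramp, with $(d+c_v)\lambda\le g/4$. For a ramp $\tau$ and $0<r<1$, put $\theta=t+r\tau(t)$ and consider
$$\big(\rho(\theta),\ \theta'm(\theta),\ S(\theta),\ \theta'^2A(\theta),\ \theta'J(\theta),\ \theta'^2P(\theta)\big).$$
This lies in $\mathcal C$, by the substitution $v\mapsto\theta'v$ and because $\theta'\ge1$. It solves (2) with the mean-zero force $r\tau''m(\theta)$.

Average in $r$ against a probability density in $C_c^\infty(0,1)$. The result is smooth for $t>0$, and its force satisfies $|f|\le\tau''K$. Choose $\tau$ so that $|\mathcal Rf|\le\lambda$ and $((1+\tau')^2-1)\mathcal E_0\le g/4$.

**Step 3: strictness.** Let $\delta$ be the derivative of a ramp, so small that $(e^\delta-1)P<\lambda$. Set
$$\bar w=(\rho,\ m,\ S+\delta\rho,\ A+2\lambda I-\mathcal Rf,\ J+\delta m,\ P+\lambda).$$
This solves (2), with additional entropy production $\delta'\rho\ge0$. Its energy is at most $\mathcal E_0-g/4$, and Lemma 6(c) gives strictness. The last assertion holds because all ramps are flat at $0$. ∎

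## 4. Proof of Theorem 3

Let $\mathcal A$ be the set of relaxed solutions with datum $U_0$ and $\int e\le\mathcal E_0$. It is nonempty and convex, and it contains $w(U)$ for every admissible $U$. Define
$$T^*=\sup\{T\ge0:\ \mathcal E(U(t))=\mathcal E_0\text{ for a.e. }t<T,\text{ for every }w\in\mathcal A\}.$$
By (7), every $w\in\mathcal A$ equals $w(U)$ on $(0,T^*)$. Strict convexity of $E$, applied to the midpoint of two elements, shows that they coincide there. This finishes the proof if $T^*=\infty$.

Suppose $T^*<\infty$. For each $j\ge1$ there are $w_j\in\mathcal A$ and $t_j<T^*+1/j$ with
$$g_j:=\mathcal E_0-\mathcal E(U_j(t_j-))>0.$$
Restart $w_j$ at $t_j$. Then $w=\sum2^{-j}w_j$ belongs to $\mathcal A$ and satisfies
$$\int e(w(t))\le\mathcal E_0-g(t),\qquad g(t)=\sum_{t_j<t}2^{-j}g_j.$$
The function $g$ is nondecreasing and positive for $t>T^*$.

Apply Lemma 8 from $T^*$. Add a function of $t$ to $\bar P$ so that $\int e(\bar w)=\mathcal E_0$, and put $\bar Q=-\nabla\Delta^{-1}\partial_te(\bar w)$. Now apply Proposition 4 with $\Sigma=[\underline s,\infty)$.

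By Lemma 6(b), the components $\rho,m,S,A,J$ of $z-\bar z$ are bounded in $L^\infty_tL^1_x$. So the first three equations of (4) can be summed over all boxes, also against test functions that do not vanish at $T^*$. Joining the result to the solution on $(0,T^*)$ therefore gives an admissible solution. Varying the choice in a box close to $T^*$ gives the non-uniqueness. ∎

## 5. Proof of Theorem 1

We construct a strict solution of (2) for small times, with spare energy and integrable fluxes. Lemmas 7 and 8 then extend it.

### Step 1. The gain from heat exchange

On $\{\rho_0>0\}$ put $r=\sqrt{\vartheta_0}$ and $V=1+|u_0|+r$. Then $\int\rho_0V^2<\infty$. Let
$$Y_n=\{1/n\le\rho_0,\vartheta_0\le n,\ |u_0|\le n\},$$
and fix $Y=Y_{n_0}$ on which $r$ is not a.e. constant.

The functions $\rho_0r$ and $\rho_0/r$ are linearly independent on $Y$. So there is $\psi$, vanishing off $Y$, with $|\psi|\le r/2$ and
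$$\int\rho_0r\psi<0<\int\rho_0\psi/r.$$
For $0\le a\le1$ put $p_a=\rho_0(r+a\psi)^2$. For some $c_0>0$ and all small $a$,
$$c_v\int(p_a-p_0)\le-c_0a,\qquad\int\Phi(\rho_0,p_a)\ge\int S_0+c_0a.\tag8$$
This is the only use of the temperature hypothesis.

We shall take
$$a(t)=\sum_{j\ge1}2^{-j}t^{b_j},\qquad0<b_j\le b<1.$$
For every such choice, $a(0+)=0$, and on $(0,1]$
$$t\le a\le1,\qquad0<ta'\le ba,\qquad t|a''|\le a'.$$
Until $b$ is fixed in Step 5, all constants are independent of $b$ and of the $b_j$.

### Step 2. Splitting each particle into a fan

Fix smooth nondecreasing functions $\beta,h$ on $[0,\infty)$, both constant on $[3,\infty)$. We require $\beta(\tau)=\tau$ on $[0,2]$. We require $h$ to vanish on $[0,\frac12]$, to be convex on $[0,2]$, and to satisfy $h(1)=1$.

We work on an interval $(0,\bar t\,]$ on which $tV\le\frac12$ on $Y$. The particle starting at $\xi$ becomes a Gaussian cloud with centre and width
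$$X=\xi+u_0\frac{\beta(tV)}V+\eta(t)1_Y,\qquad\varepsilon=r\frac{\beta(tV)}V+h(tV)+t^2+\psi\int_0^ta.$$
The data are evaluated at $\xi$. The drift $\eta$ is determined by $\eta(0)=\eta'(0)=0$ and $\int\rho_0\ddot X\,d\xi=0$. The cutoffs spread fast particles over the torus and then stop them, which will make the energy flux integrable.

We have $t^2\le\varepsilon\le C$ and $\varepsilon+|X-\xi|\le CtV$. Moreover, $\varepsilon\ge tr/2$ if $tV\le1$, and $\varepsilon\ge1$ if $tV\ge1$.

Let $\mathcal G$ be the standard Gaussian density and $v=\dot X+\dot\varepsilon y$. For a function $F(t,\xi,y)$, let $[F]$ be the density of the image of $F\rho_0\mathcal G(y)\,d\xi\,dy$ under $(\xi,y)\mapsto X+\varepsilon y\in\mathbb T^d$. Then
$$\partial_t[F]+\operatorname{div}[Fv]=[\dot F].\tag9$$
Set
$$\rho=[1],\quad m=[v],\quad B=[v\otimes v],\quad\Theta=[\varepsilon\ddot\varepsilon],\quad\rho_Y=[1_Y].$$
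These are smooth for $t>0$. Indeed, $\varepsilon\ge t^2$, and the time derivatives of $X$ and $\varepsilon$ are bounded uniformly in $\xi$ on compact time intervals.

Also $\rho>0$ and $B>m\otimes m/\rho$. For the latter, note that the periodic images of a cloud with $\xi\in Y$ contribute a full affine lattice of velocities at each point.

Gaussian integration by parts gives $[\ddot\varepsilon y]=-\nabla\Theta$. Hence
$$\partial_t\rho+\operatorname{div}m=0,\qquad\partial_tm+\operatorname{div}(B+\Theta I)=[\ddot X].\tag{10}$$

We record some bounds. With $W=1+V1_{\{tV\le3\}}$,
$$|v|\le C(1+|y|)W,\qquad|\varepsilon\ddot\varepsilon|\le CW^2,\qquad\int_0^{\bar t}W\,dt\le C,\qquad\int_0^{\bar t}W^3dt\le CV^2.\tag{11}$$
Direct differentiation, using $t|a''|\le a'$, shows that $|v|^2$ and $\varepsilon\ddot\varepsilon$ have total variation in time at most $C(1+|y|)^2V^2$.

Lift $\xi$ to $\mathbb R^d$, extending the data periodically. As long as $tV\le\frac12$ on $Y_n$, the clouds with $\xi\in Y_n$ are dominated by
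$$C_nt^{-d}\exp\big(-|x-\xi|^2/(C_nt^2)\big).\tag{12}$$
So $[1_{Y_n}]$ is bounded by a constant depending only on $n$. In particular $\rho_Y\le C$.

Let $0\le\chi\le1$ be smooth, supported in $[1,4]$ and equal to $1$ on $[2,3]$. Put
$$\phi(t)=\int\rho_0V^2\chi(tV),\qquad\omega(t)=t+\int_{\{tV\ge1/2\}}\rho_0V^2.$$
Then $\phi\le\omega$, the function $\omega$ decreases to $0$ as $t\downarrow0$, and by Fubini
$$\int_0^{\bar t}\big(\phi/t+|\phi'|\big)dt\le C\int\rho_0V^2.\tag{13}$$

Off $Y$, we can have $\ddot X\ne0$ or $\ddot\varepsilon<0$ only when $2\le tV\le3$. A periodized Gaussian of width at least $1$ is bounded above and below. On $Y$ we have $|\ddot X|\le C\phi$ and $\varepsilon\ddot\varepsilon\ge-Cba$. Therefore, with $R=-\mathcal R[\ddot X]$,
$$|R|\le C_1\phi,\qquad\Theta\ge-C_1(\phi+ba\rho_Y),\qquad\rho\ge ct^2\phi.\tag{14}$$

Let $C_2$ be a constant with $C_2\ge1+C_1\rho_Y$. For a scalar field $q\ge0$ to be chosen, define
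$$A=B+R+\big(\Theta+2C_1\phi+C_1ba\rho_Y-q\big)I,\qquad P=q+ba\,(C_2-C_1\rho_Y).\tag{15}$$
By (10), the mass and momentum equations in (2) hold. By (14),
$$A\ge B-qI,\qquad P\ge q+ba,\qquad\operatorname{tr}A\le C\big[(1+|y|)^2W^2\big]+C\phi.\tag{16}$$

### Step 3. Two facts about the clouds

**Pointwise convergence.** For fixed $n$ and a.e. $x$, as $t\downarrow0$,
$$\big[1_{Y_n}(1,v,v\otimes v)\big]-1_{Y_n}\big(\rho_0,\ m_0,\ \rho_0u_0\otimes u_0+p_{a(t)}I\big)\longrightarrow0,\tag{17}$$
uniformly in the choice of $a$.

To see this, let $x$ be a Lebesgue point of $1_{Y_n}(1,\rho_0,u_0,r,\psi)$ and substitute $\xi=x-t\zeta$. By (12), we may freeze the data at $x$ with an error $o(1)$. The terms $\eta$ and $t^2$ also contribute $o(1)$. What remains are the stated Gaussian moments. The function $a$ enters only through the two numbers $a(t)$ and $t^{-1}\int_0^ta$ in $[0,1]$, which gives the uniformity.

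**An entropy bound.** For a suitable constant $C$, let
$$\ell(\xi,y)=C\big(1+\log_+\rho_0+\log_+(1/r)+\log V+|y|^2\big).$$
Then $\ell\rho_0\mathcal G$ is integrable, because $S_0\in L^1$ and
$$\log_+(1/\vartheta_0)+(\gamma-1)\log_+\rho_0=-s_0+\log_+\vartheta_0+(\gamma-1)\log_+(1/\rho_0).$$
For every measurable set $D$ of starting points,
$$[1_D]\log[1_D]\le[1_D\ell].\tag{18}$$

Indeed, $[1_D](x)=\int_{\mathbb R^d}f\,d\xi$, where $f=1_D\rho_0\varepsilon^{-d}\mathcal G(y)$ and $y=(x-X)/\varepsilon$. Consider the probability density $k(\xi)=c_dt^{-d}(1+|x-\xi|/t)^{-d-1}$. Jensen's inequality gives
$$\Big(\int f\Big)\log\int f\le\int f\log(f/k).$$
Finally $\log(f/k)\le\ell$, since $t/\varepsilon\le1+2/r$ and $|x-\xi|\le CtV(1+|y|)$.

### Step 4. Choice of $q$, $S$ and $a$

Fix $j\ge1$ and put $\kappa=4^{-j}$. For $n\ge n_0$ let $D=\{\rho_0>0\}\setminus Y_n$, $\rho'=[1_{Y_n}]$ and $\rho''=[1_D]$. Define
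$$\Lambda_j=\big[1_D\big(\gamma\ell+(\gamma+1)\log(1/\kappa)\big)\big]+2\gamma\kappa\rho.$$
Choose $n=n_j$ so large that $\int\Lambda_j\le C\kappa$ and $\int_D(p_0+|S_0|)\le\kappa$. By (9) and (11), $\Lambda_j$ satisfies a conservation law whose flux has space-time $L^1$ norm at most $C\kappa$.

Convexity gives
$$\rho\log\rho\le\rho'\log\frac{\rho'}{1-\kappa}+\rho''\log\frac{\rho''}\kappa.$$
Together with (18), this yields
$$\Phi(\rho,\pi)\ge\Phi(\rho',\pi)-\Lambda_j\qquad\text{for all }\pi\ge\kappa.\tag{19}$$

Choose $K_j\ge1$, increasing in $j$, such that $\Phi(\rho',\kappa)\ge-K_j$ for small $t$, and such that on $Y_n$, for all $a\in[0,1]$,
$$p_a+(1+2/\rho_0)\,|\Phi(\rho_0,p_a)|\le K_j.$$

By (17) and Egorov's theorem, there are a set $G_j$ with $K_j|G_j^c|\le\kappa$ and a time $t_j>0$ with the following properties, for all $t\le t_j$ and every choice of $a$:

- On $G_j$, we have $\Phi(\rho',\pi)\ge\Phi(\rho_01_{Y_n},\pi)-\kappa/2$ whenever $\kappa\le\pi\le K_j+1$.
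- On $G_j\cap Y_n$, we have $\rho'\ge\rho_0/2$ and $B-m\otimes m/\rho\ge(1-\kappa/2)p_aI$.

The last inequality uses that $B-m\otimes m/\rho=[(v-m/\rho)^{\otimes2}]$ dominates the corresponding centred second moment of the clouds from $Y_n$.

Define
$$q_j=(1-\kappa)p_a1_{G_j\cap Y_n},\qquad S_j=1_{G_j\cap Y_n}\Phi\big(\rho_0,(1-\kappa)p_a\big)-K_j1_{G_j^c}-\kappa-\Lambda_j.$$
For $t\le t_j$, these choices and (19) give
$$0\le q_j\le K_j,\qquad q_jI<B-\frac{m\otimes m}\rho,\qquad S_j<\Phi(\rho,q_j+\kappa),\qquad S_j<K_j\rho,\tag{20}$$
$$\|q_j-p_a\|_{L^1_x}+\|S_j-\Phi(\rho_0,p_a)\|_{L^1_x}\le C4^{-j}.\tag{21}$$

Decrease the times so that
$$t_{j+1}<t_j,\qquad\omega(t_j)\le4^{-j},\qquad t_jK_je^{K_j}\le2^{-j}.\tag{22}$$
These times do not depend on $a$. We can therefore now choose $b_j\le b$ with $t_{j+2}^{b_j}\ge\frac12$. Then
$$a(t)\ge2^{-j-1}\quad\text{on }I_j=[t_{j+2},t_j].\tag{23}$$
So the gain (8) will dominate the errors (21).

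On the compact interval $I_j$, the strict inequalities in (20) have a uniform margin, and $\rho,m,B$ are uniformly continuous. Also $\Phi$ is concave in its second argument. We may therefore mollify $q_j$ and $S_j$ in $x$, at a scale depending only on $j$, and keep (20) and (21) on $I_j$.

Take a smooth partition of unity $\chi_j(t)$ near $t=0$, subordinate to the interiors of the $I_j$, with $\int|\chi_j'|\le2$. Put
$$q=\sum\chi_jq_j,\qquad S=\sum\chi_jS_j.$$
For large $j$ we have $4^{-j}\le ba$ on $I_j$. So (16), (20) and concavity give, on $[t_{j+1},t_j]$ for large $j$,
$$A>m\otimes m/\rho,\qquad S<\Phi(\rho,P),\qquad S<K_j\rho,\qquad bt\le P\le CK_j.\tag{24}$$

### Step 5. Energy, entropy and their fluxes

From the definitions of $X$ and $\varepsilon$,
$$\int\operatorname{tr}B=\int\rho_0|u_0|^2+d\int p_a+O(\omega),\qquad\|\Theta\|_{L^1_x}\le C(\omega+ba).$$
Write $e=\frac12\operatorname{tr}A+c_vP$. By (15), (21) and (22), on $[t_{j+1},t_j]$,
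$$\int e=\mathcal E_0+c_v\int(p_a-p_0)+O(ba+4^{-j}),\qquad\int S=\int\Phi(\rho_0,p_a)+O(4^{-j}).$$
Fix $b$ small compared with $c_0$. By (8) and (23), there is $t_*>0$ such that on $(0,t_*]$ the inequalities (24) hold and
$$\int e\le\mathcal E_0-\tfrac12c_0a,\qquad\int S>\int S_0.\tag{25}$$
Subtract from $S$ the positive function of time $\int S-\int S_0$. This preserves (24) and makes $\int S$ constant.

As $t\downarrow0$, dominated convergence gives
$$(\rho,m,B)\rightharpoonup(\rho_0,\ m_0,\ \rho_0u_0\otimes u_0+p_0I)$$
as measures. By (21), $q\to p_0$ and $S\to S_0$ in $L^1$. The remaining terms of (15) tend to zero in $L^1$. Hence
$$(\rho,m,e,S)\rightharpoonup(\rho_0,m_0,E_0,S_0).\tag{26}$$

Call a smooth function $F$ *balanced* if $\partial_tF=\operatorname{div}F_1+F_2$, with $F_1,F_2$ smooth and integrable on $(0,t_*]\times\mathbb T^d$. In that case $F-\int F$ satisfies a conservation law with the smooth integrable flux
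$$-F_1-\nabla\Delta^{-1}\Big(F_2-\int F_2\Big).$$

The functions $\operatorname{tr}B$, $\Theta$ and $a\rho_Y$ are balanced, by (9), (11) and the variation bounds. So are $a$ and $\phi$, the latter by (13). Next,
$$\partial_tq=\sum\chi_j\partial_tq_j+\sum\chi_j'(q_j-p_a)$$
is integrable, by (21) and the bound $\|\partial_tq_j\|_{L^1_x}\le Ca'$. The same computation applies to $S$, with the additional summable fluxes of the $\Lambda_j$.

Since $R$ is traceless, it follows that both $e$ and $S$ are balanced. In particular, there is a smooth integrable $J$ with $\partial_tS+\operatorname{div}J=0$. We have constructed a smooth solution $w$ of (2) on $(0,t_*]$. It is $\mathbb R$-strict by (24) and Lemma 5.

### Step 6. Extension and conclusion

By the localization step in Proposition 4 and compactness, finitely many values of $\sigma$ suffice to represent $w$ on $[t_*/2,t_*]\times\mathbb T^d$. On that interval, $w$ is therefore a relaxed solution in the sense of Section 3, for some $\underline s$.

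Restart it at $t_*$. By (7) and (25), its energy after $t_*/2$ stays below $\mathcal E_0$ by a fixed positive amount. Apply Lemma 8 from $t_*/2$. We obtain a smooth $\mathbb R$-strict solution $\bar w$ of (2) on $(0,\infty)$ that equals $w$ for $t\le t_*/2$.

Add $(\mathcal E_0-\int e(\bar w))/c_v$ to $\bar P$. This is positive and tends to $0$ as $t\downarrow0$, so it preserves strictness, (24) and (26). Because $e$ is balanced, (3) now has a smooth solution $\bar Q$ that is integrable near $t=0$. Extend it to all times by patching with $-\nabla\Delta^{-1}\partial_te(\bar w)$, using a cutoff in $t$.

By (26), $(\bar w,\bar Q)$ satisfies the weak form of (2) and (3) with the prescribed initial terms.

It remains to bound $N^*_{\bar P}(\bar z)$ near $t=0$. We have $\rho\le Ct^{-2d}$ and $\bar P\ge bt$. So by (24), on $[t_{j+1},t_j]$ we can choose $\sigma$ in Lemma 5 with
$$-C\log(1/t)\le\sigma\le K_j.$$
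By (14), (16) and Hölder's inequality,
$$\rho\bar v^3=(\operatorname{tr}A)^{3/2}\rho^{-1/2}\le C\big[(1+|y|)^3W^3\big]+C\phi/t.$$
Thus (6) gives
$$N^*_{\bar P}(\bar z)\le N(\bar z)+C\big[(1+|y|)^3W^3\big]+C\frac\phi t+C\rho(1+\bar v)\Big(\log\frac1t+K_je^{K_j}\Big).$$
The first term is integrable by Step 5, the second by (11), and the third by (13). The fourth is integrable by (22), since $\int\rho(1+\bar v)\,dx\le C$.

Replace the step functions of $t$ and of $tV$ in this bound by slightly larger continuous ones. For $t>0$, $N^*_{\bar P}(\bar z)$ is locally bounded, by the localization step. So it has a continuous majorant $H$ that is integrable on $(0,T)\times\mathbb T^d$ for every $T$.

Apply Proposition 4 with this $H$. The components $S,J,Q$ of $z$ are integrable up to $t=0$ by the bound on $N$. The components $\rho,m,A$ are integrable because mass and energy are bounded. We may therefore sum (4) over all boxes against test functions that do not vanish at $t=0$. Each of the infinitely many resulting fields is an entropy solution with the given datum, tame on $(0,\infty)$. ∎

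## 6. Proof of Theorem 2

Choose smooth functions $g_j\ge0$ on $\mathbb T$ inductively so that, with $f_k=g_1+\dots+g_k$ and $f_0=0$,
$$\|g_j\|_3\ge j,\qquad\|g_j\|_2\le2^{-j}\min_{k<j}\exp\big(-k\|f_k'\|_\infty\big).$$
Tall narrow bumps achieve this. Then $f=\sum g_j$ lies in $L^2\setminus L^3$, and
$$\|f-f_k\|_2\le2^{-k}\exp\big(-k\|f_k'\|_\infty\big).$$
Take $\rho_0=\vartheta_0=1$ and $u_0=f(x_2)e_1$, so that $S_0=0$.

Suppose an entropy solution exists on $[0,T)$. For a.e. $t$ it satisfies $\int\rho=1$, $\int E=\mathcal E_0$ and $\int S\ge0$.

The pressure $p=\rho^\gamma e^{S/\rho}$ is strictly convex in $(\rho,S)\in(0,\infty)\times\mathbb R$. Hence
$$\Psi=c_v\big(p-1-\gamma(\rho-1)-S\big)$$
is nonnegative and vanishes only at $(\rho,S)=(1,0)$. In vacuum it equals $1$.

Define the relative energy
$$\mathcal H_k(t)=\int\Big(\tfrac12\rho|u-f_ke_1|^2+\Psi\Big)\le\mathcal E_0-c_v+\int\Big(\tfrac12\rho f_k^2-m_1f_k\Big).$$
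At $t=0$ the right side equals $\frac12\|f-f_k\|_2^2$. By the mass and momentum equations, its time derivative is
$$-\int\rho\,(u_1-f_k)\,u_2\,f_k'\le\|f_k'\|_\infty\mathcal H_k.$$
Grönwall's inequality gives, for a.e. $t$,
$$\mathcal H_k(t)\le\tfrac12e^{t\|f_k'\|_\infty}\|f-f_k\|_2^2\longrightarrow0\qquad(k\to\infty).$$
So $\Psi=0$, which gives $\rho=p=1$, and then $u=fe_1$. The energy flux has size at least $f^3/2$, which is not integrable. This contradicts the definition of an entropy solution. ∎

The steady shear flow is the unique admissible solution for this datum. The only obstruction to its being an entropy solution is the non-integrable energy flux.
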